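\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cB}{\overline{B}}
\newcommand{\cond}{\operatorname{cond}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title{Robustly transitive and stably ergodic foliations\\ on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a closed manifold of dimension at least four carries a robustly transitive and stably ergodic foliation with leaves of dimension $p\ge2$ as soon as it carries any smooth foliation of that dimension. In codimension at least two, every smooth foliation with $p\ge2$ can be deformed through foliations into such an example. For all foliations $C^1$-close to the result, the leaves that are not dense fill a compact set of Hausdorff dimension at most $p+1$. The construction realises finitely many covering and cone conditions by holonomy maps.
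\end{abstract}

\section{Introduction}

The first robustly transitive systems that are not hyperbolic are due to Shub~\cite{Shub} and Ma\~n\'e~\cite{Mane}, and the first stably ergodic ones to Grayson, Pugh and Shub~\cite{GPS}. A basic problem is to decide which manifolds carry such systems. We solve this problem for foliations with leaves of dimension at least two, on closed manifolds of dimension at least four.

Throughout, $M$ is a closed connected smooth manifold of dimension $n=p+q$, with $q\ge1$. A $C^r$ foliation of dimension $p$ is an integrable field of $p$-planes of class $C^r$, and we use the $C^1$ topology on plane fields.

\begin{definition}[Robust transitivity and stable ergodicity]
A smooth foliation is \emph{robustly transitive} if it has a $C^1$-neighbourhood in which every foliation has a dense leaf. It is \emph{stably ergodic} if it has a $C^1$-neighbourhood in which every $C^2$ foliation is ergodic, meaning that every Borel union of leaves has zero or full Lebesgue measure.
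\end{definition}

For diffeomorphisms and flows, robust transitivity forces a dominated splitting~\cite{BDP,Vivier}, and this restricts the manifold. For example, $S^5$ has non-singular flows but no robustly transitive one, because it has no field of $2$-planes. For $n=3$ and $p=2$ there is a different obstruction: every smooth foliation of $S^3$ by surfaces has a Reeb component~\cite{Novikov}, and hence no dense leaf. Our first result says that there is no obstruction in any of the remaining dimensions.

\begin{theorem}[Manifolds with robustly transitive foliations]\label{th:exist}
Let $n\ge4$ and $2\le p<n$. Then $M$ carries a robustly transitive and stably ergodic foliation of dimension $p$ if and only if it carries a smooth foliation of dimension~$p$.
\end{theorem}

In codimension $q\ge2$, Thurston~\cite{Thurston} proved that a plane field is homotopic to a smooth foliation if $p=2$, or if its normal bundle is trivial. With his theorem, and that of Meigniez~\cite{Me17} for $q=1$, we obtain examples on $S^7$ for every $p$ from $2$ to $6$. The main part of Theorem~\ref{th:exist} is the case $q\ge2$, for which we prove a stronger statement.

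\begin{theorem}[Deformation through foliations]\label{th:deform}
Let $\F$ be a smooth foliation of $M$ with $p\ge2$ and $q\ge2$. There are a smooth path of smooth foliations $\F_t$, $t\in[0,1]$, with $\F_0=\F$, and a $C^1$-neighbourhood of $\F_1$ in which every foliation $\G$ has the following properties:
\begin{enumerate}
\item[(i)] the union of the leaves of $\G$ that are not dense is a compact set of Hausdorff dimension at most $p+1$;
\item[(ii)] if $\G$ is $C^2$, then it is ergodic.
\end{enumerate}
\end{theorem}

Since $p+1<n$, the dense leaves fill an open set of full measure. The theorem applies, for instance, to the Hopf fibration $S^7\to S^4$ and to the projection $S^2\times S^2\to S^2$, although all small perturbations of these foliations have only compact leaves.

Both results rest on one criterion. We write $B^k_r$ for the open ball of radius $r$ about the origin of $\R^k$. Holonomy maps are defined in Section~\ref{sec:hol}, and $\Gamma$ is a finite family of affine contractions of $\R^q$, specified in Section~\ref{sec:cover}, that depends only on $q$.

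\begin{theorem}[Criterion in terms of holonomy maps]\label{th:crit}
Let $\F$ be a smooth foliation with a transversal $T$, identified with $B^q_3$. Call a leaf \emph{exceptional} if it misses $B^q_1\subset T$, and assume the following.
\begin{enumerate}
\item[(F1)] For every $g\in\Gamma$ there is $R_g\in O(q)$ such that $g\circ R_g:\cB^q_2\to T$ is a holonomy map.
\item[(F2)] Either there are no exceptional leaves, or $q\ge2$ and there is a transversal disc $\Sigma=[-a,a]\times\cB^{q-1}_a$, with coordinates $(s,w)$, such that
\begin{itemize}
\item every exceptional leaf meets $\inter\Sigma$, and meets $\Sigma$ only in $\{w=0\}$;
\item for some $b\in(0,a)$, a linear map $(s,w)\mapsto(\lambda s,\Lambda w)$ with $|\lambda|\le\frac12$ and $\|\Lambda^{-1}\|\le\frac12$ is a holonomy map from $[-a,a]\times\cB^{q-1}_b$ to $\inter\Sigma$.
\end{itemize}
\end{enumerate}
Then (i) and (ii) hold for all foliations $\G$ that are $C^1$-close to $\F$. If $\F$ has no exceptional leaves, then all leaves of every such $\G$ are dense.
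\end{theorem}

Condition (F1) uses known mechanisms. Covering properties, combined with cone conditions, are the standard way to recognise a blender~\cite{BD,CKOZ}. For iterated function systems they give robust minimality~\cite{GHS,HN}. The use of a covering property for derivatives to obtain stable ergodicity is due to Fakhari, Nassiri and Rajabzadeh~\cite{FNR}. Suspensions of such actions give foliations, but only on flat bundles. Loray and Rebelo~\cite{LR} found open sets of minimal and ergodic holomorphic foliations of $\mathbb{CP}^n$, but these have singular points.

On a prescribed manifold, the closest work is that of Meigniez. He constructs foliations of codimension one with all leaves dense~\cite{Me17}, a result that we use for $q=1$, and he refines Thurston's construction in higher codimension~\cite{Me21}. We claim no priority for density of leaves by itself. To our knowledge, robustness and stable ergodicity in this generality are new, as is the deformation in Theorem~\ref{th:deform}.

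The difficulty is to obtain (F1) and (F2) together. We create holonomy with a plug of the type used by Thurston~\cite{Thurston}. This plug traps an open set of leaves, and a second plug that releases them would trap others. We therefore pass the plug through itself, as in Kuperberg's self-insertion for flows~\cite{Kuperberg}, and arrange that the only leaves still trapped are governed by a single linear saddle.

Section~\ref{sec:prel} collects preliminaries, and Section~\ref{sec:crit} contains the proof of Theorem~\ref{th:crit}, apart from a distortion estimate that is given in the Appendix. We prove Theorem~\ref{th:deform} in Section~\ref{sec:deform}, and complete Theorem~\ref{th:exist} in Section~\ref{sec:one}. Section~\ref{sec:disc} describes what remains open.

\section{Background and preliminaries}\label{sec:prel}

A \emph{flow box} is a chart $\R^p\times\R^q$ in which the foliation is \emph{horizontal}, that is, its leaves are the sets $\R^p\times\{u\}$. A \emph{transversal} is an embedded $q$-dimensional submanifold without boundary that is transverse to the leaves. A \emph{transversal disc} is a compact convex body in a chart of a transversal. A \emph{leaf path} is a path tangent to the foliation, and a set is \emph{saturated} if it is a union of leaves.

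\subsection{Holonomy maps}\label{sec:hol}

Let $K\subset M$ be a compact disc of any dimension, and let $T$ be a contractible transversal. A smooth map $h:K\to T$ is a \emph{holonomy map} if there is a smooth family of leaf paths $\gamma_y$, $y\in K$, from $y$ to $h(y)$. We recall why such maps persist.

\begin{lemma}\label{lem:persist}
For every foliation $\G$ that is $C^1$-close to $\F$ there is a $C^1$ map $h_\G:K\to T$ that sends each point into its own leaf of $\G$. It is $C^2$ if $\G$ is $C^2$, and $h_\G\to h$ in $C^1$ as $\G\to\F$.
\end{lemma}

\begin{proof}
Choose smooth vector fields $X_i$ that span $T\F$, and write $\dot\gamma_y(t)=\sum a_i(t,y)X_i(\gamma_y(t))$ with smooth $a_i$. Replace each $X_i$ by its orthogonal projection to $T\G$, and solve the resulting equation with initial point $y$. The endpoint is close to $h(y)$. In a flow box of $\F$ around $T$, move this endpoint to $T$ along the lift to $\G$ of a radial segment in $\R^p$. The claims follow from the dependence of solutions of differential equations on parameters.
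\end{proof}

\subsection{A covering family of affine contractions}\label{sec:cover}

For an invertible $q\times q$ matrix put $\cond L=\|L\|\,\|L^{-1}\|$. If $\cond L\le2$, then $A=L^{-1}/\|L^{-1}\|$ satisfies $\|A\|=1$, $\|A^{-1}\|\le2$ and $\cond(LA)=1$. By compactness, there is a finite set $\mathcal A$ of matrices with $\|A\|=1$ and $\|A^{-1}\|\le2$ such that every $L$ with $\cond L\le2$ has $\cond(LA)<\frac32$ for some $A\in\mathcal A$. Let $\mathcal C$ be a finite $\frac1{40}$-dense subset of $\cB^q_1$, and define
\[
\Gamma=\{\,y\mapsto c+\tfrac1{10}Ay \mid c\in\mathcal C,\ A\in\mathcal A\,\}.
\]

\begin{lemma}[Covering property]\label{lem:cover}
For each $g\in\Gamma$, let $\tilde g:\cB^q_2\to\R^q$ be a $C^1$ map whose values and derivatives are within $\frac1{200}$ of those of $g\circ R_g$, where $R_g\in O(q)$. Then $\tilde g$ is an embedding into $B^q_2$ with $\|D\tilde g\|\le\frac18$ and $\|(D\tilde g)^{-1}\|\le23$. Moreover, for every $y\in\cB^q_1$ and every $L$ with $\cond L\le2$, there are $g\in\Gamma$ and $y'\in\cB^q_1$ such that
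\[
\tilde g(y')=y\qquad\text{and}\qquad \cond(L\,D\tilde g(y'))\le2 .
\]
\end{lemma}

\begin{proof}
The statement is unchanged when $\tilde g$ is precomposed with an orthogonal map, so we take $R_g=\mathrm{Id}$. Then $\tilde g(y)=c+\frac1{10}A(y+\xi(y))$ with $|\xi|,\|D\xi\|\le\frac1{10}$, which gives the first claims. Choose $c$ with $|y-c|\le\frac1{40}$, and $A$ with $\cond(LA)<\frac32$. The map $y'\mapsto10A^{-1}(y-c)-\xi(y')$ is a contraction of $\cB^q_1$, and its fixed point satisfies $\tilde g(y')=y$. Finally, $\cond(L\,D\tilde g(y'))\le\frac32\cdot\frac{11}{9}<2$.
\end{proof}

\subsection{Bands and detours}

\begin{lemma}[Bands]\label{lem:bands}
Let $p,q\ge2$, and let $\Delta_0,\dots,\Delta_m$ be disjoint transversal discs. Let $O$ be a connected open set that contains a smooth boundary point $y_i$ of each $\Delta_i$. Then $\Delta_0$ can be joined to each of the other discs by a thin band such that:
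\begin{itemize}
\item the closures of the bands lie in $O$, and meet the discs only close to the $y_i$;
\item the union $V$ of the bands and the interiors of the discs is a connected transversal, whose closure is a compact subset of a larger transversal.
\end{itemize}
\end{lemma}

\begin{proof}
Prolong the discs slightly. They have codimension $p\ge2$, so we can join them by disjoint embedded arcs in $O$ that run in the prolongations near their ends and otherwise miss them. Tangency to the foliation has codimension $q\ge2$, so generic such arcs are nowhere tangent to it. The complements of $T\F$ that contain a given transverse line form an affine space. Hence, the tangent lines of each arc extend to a field of complements that agrees near the ends with the tangent spaces of the prolongations. Exponentiate these fields, using a metric for which the prolongations are totally geodesic.
\end{proof}

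For such a $V$, or for a closed transversal, the closed discs $D_v$ of a small fixed radius in the leaves, centred at the points $v\in V$, form a tubular neighbourhood. A compact leaf path meets only finitely many of them, and their boundaries are connected when $p\ge2$. Thus, a leaf path with endpoints outside the open discs can be changed, along the spheres $\partial D_v$, into one that avoids all the open discs. We call this a \emph{detour}.

\section{Proof of Theorem~\ref{th:crit}}\label{sec:crit}

Write $B=B^q_1\subset T$, and let $Z$ be the union of the leaves of $\G$ that miss $B$. This set is compact, and none of its leaves is dense.

For $\G$ close to $\F$, condition (F1) and Lemma~\ref{lem:persist} give maps $\tilde g$ as in Lemma~\ref{lem:cover}, which move points within their leaves of $\G$. Fix $y_0\in\cB$. Starting from $L_0=\mathrm{Id}$ and applying Lemma~\ref{lem:cover} repeatedly, we find $g_k\in\Gamma$ and $y_k\in\cB$, with $\tilde g_k(y_k)=y_{k-1}$, such that
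\begin{equation}\label{eq:G}
G_k=\tilde g_1\circ\dots\circ\tilde g_k,\qquad G_k(y_k)=y_0,\qquad L_k=DG_k(y_k),\qquad \cond L_k\le2 .
\end{equation}
For any $y\in\cB$, the point $G_k(y)$ lies on the leaf of $y$, and $|G_k(y)-y_0|\le2\cdot8^{-k}$. So the closure of any leaf outside $Z$ contains $B$. Being saturated, this closure contains $M\setminus Z$.

It remains to bound $Z$. If all leaves of $\F$ through a compact set meet a given transversal, then the same holds for all nearby $\G$. This follows from Lemma~\ref{lem:persist}, applied to finitely many small $n$-balls. In particular, $Z$ is empty if $\F$ has no exceptional leaves.

In the other case of (F2), put $\Sigma_0=[-a,a]\times\cB^{q-1}_b$. For $\G$ close to $\F$, every leaf meets $B\cup\inter\Sigma$, and every leaf through $\Sigma\cap\{|w|\ge b\}$ meets $B$. Hence, $Z$ is the saturation of $Z_0=Z\cap\Sigma$, and $Z_0\subset\Sigma_0$. Let $H:\Sigma_0\to\inter\Sigma$ be the continuation of the linear map in (F2). Then $H(Z_0)\subset Z_0$.

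We may assume that, in the norm $\max(|s|,|w|)$, the derivative of $H$ is within $\frac1{10}$ of the linear map. Suppose that two points of $Z_0$ differ by $(s,w)$ with $|w|>|s|$. Their images then differ by $(s',w')$ with
\[
|s'|\le\tfrac35|w|\qquad\text{and}\qquad|w'|\ge\tfrac{19}{10}|w| .
\]
Thus, $|w'|>|s'|$, and iteration contradicts the boundedness of $Z_0$. So $Z_0$ is a Lipschitz graph over a subset of the $s$-axis. Since $Z$ is a countable union of $C^1$ images of subsets of $Z_0\times\R^p$, its Hausdorff dimension is at most $p+1<n$.

In both cases $Z$ is a nowhere dense null set. The leaves outside $Z$ are therefore dense, and (i) follows.

Now let $\G$ be $C^2$, and let $Y$ be a saturated Borel set. By Lemma~\ref{lem:erg} in the Appendix, one of the sets $B\cap Y$ and $B\setminus Y$ is null in $T$. Its saturation is null in $M$. Since $Z$ is also null, so is one of $Y$ and $M\setminus Y$. This proves (ii). \qed

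\section{Deformations in codimension at least two}\label{sec:deform}

We now prove Theorem~\ref{th:deform}. Fix a flow box of $\F$, with coordinates $(x,u)\in\R^p\times\R^q$, where $u=(s,w)\in\R\times\R^{q-1}$. Let $e_1$ be the first unit vector of $\R^p$.

The deformation has two stages. The first inserts a plug, in which leaf paths lead from a level $u$ to another level $\Phi(u)$. For the second, we surround the plug by a family of spheres in the leaves. We then shrink these spheres and continue the family along a long transversal, which also enters the plug. Twisting the foliation along this family lets us connect prescribed pairs of transversal discs through the one plug.

\subsection{The plug}

\begin{lemma}\label{lem:plug}
There is a smooth path of foliations from $\F$ to a foliation $\F'$, constant outside a compact subset of $B^p_1\times B^q_1$, with the following property. There are a point $u_*\in B^q_1$ and an orientation-preserving diffeomorphism $\Phi$ between open subsets of $B^q_1$, defined near $u_*$ and with $\Phi(u_*)\ne u_*$. For $u$ near $u_*$, the segment from $2e_1$ to $-2e_1$ lifts to a leaf path $\ell_u\subset\R^p\times B^q_1$ of $\F'$ from $(2e_1,u)$ to $(-2e_1,\Phi(u))$, which depends smoothly on~$u$.
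\end{lemma}

\begin{proof}
Take a smooth $\beta\ge0$ with compact support in $B^p_1$ that equals $1$ on $B^p_{3/4}$, and put
\[
\zeta(x)=|x|^2-\tfrac14+\mathrm{i}\,x_1\beta(x),\qquad a=|\zeta|,\qquad \vartheta=\tfrac1{2\pi}\arg\zeta .
\]
Choose $\eta>0$ so small that $\{a\le4\eta\}$ lies in $B^p_{3/4}$ and misses the $x_1$-axis. On this set $\zeta$ is a submersion, so $da\ne0$ wherever $0<a\le4\eta$.

Since $q\ge2$, there is an open set $\Omega\subset B^q_1$ with coordinates $(\varphi,z)\in\R/\Z\times\R^{q-1}$. Choose the following smooth functions:
\begin{itemize}
\item $f(z)$, with compact support and equal to $\frac12$ near $z=0$;
\item $\chi(a)$, equal to $0$ for $a\le2\eta$ and to $1$ for $a\ge3\eta$;
\item $\mu(a,z)\in[0,1]$, with compact support in $(\eta,4\eta)\times\R^{q-1}$ and equal to $1$ on $[2\eta,3\eta]\times\operatorname{supp}f$.
\end{itemize}
On $\R^p\times\Omega$ define
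\[
\alpha=d\varphi-t_2f\chi\,d\vartheta,\qquad \omega=(1-t_1\mu)\,\alpha+t_1\mu\,da ,
\]
where first $t_1$ runs from $0$ to $1$ with $t_2=0$, and then $t_2$ runs from $0$ to $1$ with $t_1=1$.

On a slice $z=\mathrm{const}$ the form $\omega$ has no zeros, because either $\omega(\partial_\varphi)\ne0$ or $\omega=da\neq0$. On the slice we also have $(1-t_1\mu)\,d\alpha=0$, since either $t_2=0$, or $t_1\mu=1$ on the support of $f\chi'$. Hence, $d\omega=-t_1\partial_a\mu\;da\wedge\alpha$ and $\omega\wedge d\omega=0$ there. So $\ker\omega\cap\ker dz$ is a foliation. It is horizontal when $t_1=t_2=0$, and always horizontal outside a fixed compact subset of $B^p_1\times\Omega$. We extend it by $\F$, and reparametrise the path to make it smooth.

Over the $x_1$-axis, the final form is $d\varphi-f\,d\vartheta$, and $\vartheta$ increases by $1$ from $2e_1$ to $-2e_1$. Thus, we may take $\Phi(\varphi,z)=(\varphi+\frac12,z)$, and $u_*$ any point with $z=0$.
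\end{proof}

\subsection{Construction of the transversal}

Put $J=(-1,9)\times B^{q-1}_1$, which contains $B^q_1$, and let $x_0=8e_1$. We consider the compact sets
\begin{align*}
Q&=\{(x,u)\mid u\in\overline J,\ |x|\le5,\ \text{and either }|x|\ge2\text{ or }s\ge3\},\\
P&=\{(x,u)\mid |x-x_0|\le1,\ |u|\le3\},\\
X&=\{(x,u)\mid u\in\overline J,\ |x|\le1,\ s\le2\}\ \cup\ \bigl(M\setminus(B^p_{10}\times B^q_{20})\bigr).
\end{align*}
They are pairwise disjoint. The set $Q$ is a cup around the plug, with a solid bottom in $\{s\ge3\}$. The plug lies in $X$, and every leaf of $\F'$ meets $X$. Points inside the cup can leave it in the direction of decreasing $s$, so the open set
\[
O=M\setminus(Q\cup P\cup\ell_{u_*})
\]
is connected. The transversal in Theorem~\ref{th:crit} will be $T=\{x_0\}\times B^q_3$.

Let $k=2|\Gamma|+1$, and choose distinct points $x_1,\dots,x_k$ with $0<|x_j-x_0|<1$. We start from the disjoint transversal discs
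\[
\Delta=\{0\}\times\{|u-(9,0)|\le\tfrac12\},\qquad
E=\{0\}\times[1,6]\times\cB^{q-1}_2,\qquad
T_j=\{x_j\}\times\cB^q_4 .
\]
The disc $\Delta$ sticks out of the bottom of the cup, while $E$ enters the bottom from the inside. We write $\hat u=(0,u)$ for the points of $E$.

Next, we add finitely many closed transversal balls $W_1,\dots,W_m$, called \emph{windows}, such that
\begin{equation}\label{eq:win}
\text{each point of $X$ is joined to a window by a leaf path of $\F'$ that avoids $Q$.}
\end{equation}
To find them, cover $X$ by finitely many flow boxes of $\F'$ that miss $Q\cup P$, in such a way that the parts $\R^p\times\cB^q_1$ of these boxes still cover $X$. Treat the boxes in turn. Each plaque contains a point outside $\ell_{u_*}$ and outside all discs chosen so far, and so a small vertical ball through that point is disjoint from them. Finitely many such balls meet all plaques in $\R^p\times\cB^q_1$, and a small horizontal shift makes them pairwise disjoint. We choose each window in the interior of a slightly larger ball $W_i^+\subset O$, with the $W_i^+$ disjoint from each other and from $\Delta$, $E$ and the $T_j$.

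Apply Lemma~\ref{lem:bands} in $O$ to $\Delta_0=\Delta$, $E$, the $T_j$ and the $W_i^+$. We attach the bands to $\Delta$ near $u=(\frac{19}2,0)$, and to $E$ near $u=(1,0)$. The resulting connected transversal $V$ meets $Q$ only in $\inter\Delta\cup\inter E$, and meets $P$ only in the $T_j$.

Take a metric that is Euclidean on $B^p_{10}\times B^q_{20}$. For $v\in V$, let $D_v$ be the closed disc of radius $5\varepsilon$ about $v$ in its leaf of $\F'$. We choose $\varepsilon<\frac15$ so small that:
\begin{itemize}
\item the discs $D_v$ form a tubular neighbourhood, whose closure misses $\ell_{u_*}$ and $T$;
\item those centred on the bands or on the $W_i^+$ miss $Q\cup P$;
\item those centred on the $T_j$ lie in $\{|x-x_0|<1\}$.
\end{itemize}
Let $N$ be the union of the open discs. Finally, fix a closed ball $D$ about $u_*$ so small that $D\cap\Phi(D)=\emptyset$ and the paths $\ell_u$, $u\in D$, miss $\overline N$.

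\subsection{The collar and its twist}

Form a connected $q$-manifold $U$ from the disjoint union of $J$ and $V$, by identifying $u\in J$ with $(0,u)$ whenever $(0,u)\in\inter\Delta$. No identification is made along $E$, so $u\in J$ and $\hat u\in E$ are different points of $U$. The space $U$ is Hausdorff because $V$ misses $\partial\Delta\cap Q$.

Let $\rho(s)\in[\varepsilon,1]$ be smooth, with $\rho=1$ for $s\le7$ and $\rho=\varepsilon$ for $s\ge8$. To each point of $U$ and each $r\in[2,5]$ we assign a sphere in a leaf of $\F'$:
\begin{itemize}
\item to $u\in J$, the sphere $\{(x,u)\mid |x|=r\rho(s)\}$, which lies in $Q$;
\item to $v\in V$, the sphere of radius $r\varepsilon$ about $v$ in $D_v$.
\end{itemize}
The two rules agree at identified points, and by the choice of $\varepsilon$ all the spheres are disjoint. Their union $C$ is the total space of a sphere bundle
\[
(r,\pi):C\to[2,5]\times U ,
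\]
and the leaves of $\F'$ in $C$ are the fibres of $\pi$. For $v\in U$, let $S^-_v$ and $S^+_v$ be the spheres with $r=2$ and $r=5$, respectively.

Let $\psi^t$, $t\in[0,1]$, be a compactly supported isotopy of $U$ from the identity to a map $\psi$. Take a smooth $c(r)\in[0,1]$ that equals $1$ for $r\le3$ and $0$ for $r\ge4$. The fibres of the submersions
\[
(\psi^{\,t\,c(r)})^{-1}\circ\pi:C\to U
\]
agree with the leaves of $\F'$ outside a compact subset of $\{3\le r\le4\}$. They therefore define a smooth path of foliations of $M$ from $\F'$ to a foliation $\F''$. By construction,
\begin{equation}\label{eq:twist}
\text{each leaf of $\F''$ in $C$ is a connected shell that joins some $S^+_v$ to $S^-_{\psi(v)}$.}
\end{equation}
We take $\psi=\tau\circ\sigma\circ\psi_1$, with three factors that are now defined. Each is isotopic to the identity with compact support.

\medskip\noindent\emph{The map $\psi_1$.}
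We select pairwise disjoint closed balls $K_i,K_i'\subset V$ and diffeomorphisms $h_i:K_i\to K_i'$ of two kinds.
\begin{itemize}
\item For each $g\in\Gamma$ we use its own two indices $j,j'<k$, and the map $(x_j,y)\mapsto(x_{j'},g(R_gy))$ on $\{x_j\}\times\cB^q_2$.
\item For each window we use a diffeomorphism from it onto a small ball in $\{x_k\}\times B^q_1$.
\end{itemize}
The set $E_0=\{\hat u\mid2\le s<6,\ |w|\le1\}$ is closed in $U$. Its complement $U\setminus E_0$ is connected, and contains $J$ and all the selected balls. Choose embeddings $\iota_i:K_i\to\inter D\subset J$ with disjoint images. If $U\setminus E_0$ is orientable, we choose the $\iota_i$, the $R_g$ and the maps of the windows so that all $\iota_i$ and $h_i$ preserve orientation.

In a connected manifold of dimension at least two, two embeddings of a finite disjoint union of balls are related by a compactly supported isotopy, provided they agree in orientation when the manifold is orientable. This is the disc theorem~\cite[Chapter~8]{Hirsch}. It gives $\psi_1$, compactly supported in $U\setminus E_0$, with
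\[
\psi_1=\iota_i\ \text{ on }K_i,\qquad \psi_1=\Phi\circ\iota_i\circ h_i^{-1}\ \text{ on }K_i' .
\]

\medskip\noindent\emph{The maps $\sigma$ and $\tau$.}
Consider an embedded arc in $U$ that follows the $s$-axis of $J$ from $s=1$ to $\Delta$, runs through a band to $E$, and then follows the $s$-axis of $E$ up to $s=5$. Thickening it gives an embedding $\theta:(1,15)\times B^{q-1}_{2\delta}\to U$, for some $\delta\le\frac12$, with
\[
\theta(t,w)=(t,w)\in J\ \text{ for }t\le7,\qquad
\theta(t,w)=(0,t-10,Rw)\in E\ \text{ for }t\ge12 ,
\]
where $R\in O(q-1)$. Its remaining part misses $J\cap\{s\le7\}$ and $E\cap\{s\ge2\}$.

Let $\sigma$ be supported in $\inter E$, preserve $s$, and multiply $w$ by $\delta$ on $E_0\cap\{s\le5\}$. Let $\kappa$ be a compactly supported diffeomorphism of $(1,15)$ with
\[
\kappa([12,13])\subset(1,2),\qquad \kappa(t)=4+10(t-14)\ \text{ for }13.9\le t\le14.2 .
\]
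Let $\tau$ be supported in the image of $\theta$, and send $\theta(t,w)$ to $\theta(\kappa(t),w)$ for $|w|\le\delta$.

\medskip
We record the properties of $\psi$ that are needed. Both $\sigma$ and $\tau$ are the identity on $D\cup\Phi(D)$, so
\begin{equation}\label{eq:pair}
\psi(K_i)\subset D,\qquad \psi\circ h_i=\Phi\circ\psi\ \text{ on }K_i .
\end{equation}
For $\hat u\in E_0$ we have $\psi(\hat u)=\theta(\kappa(s+10),\delta R^{-1}w)$ if $s<5$, and $\psi(\hat u)\in E$ if $s\ge5$. In particular,
\begin{equation}\label{eq:back}
\psi(\hat u)\in J\cap\{1<s<2\}\qquad\text{for $u\in J$ with }2\le s\le3 .
\end{equation}
Put
\[
J_0=J\cap\{3<s<6\},\qquad F=\{\hat u\mid u\in J_0\},\qquad H(s,w)=\bigl(4+\tfrac{s-4}{10},\,\delta^{-1}Rw\bigr).
\]
The same formulas show that, for $u\in J_0$,
\begin{equation}\label{eq:saddle}
\psi^{-1}(u)\in F\iff|w|<\delta,\qquad\text{and then}\quad\psi^{-1}(u)=\widehat{H(u)} .
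\end{equation}

\subsection{Validation of conditions (F1) and (F2)}

\begin{lemma}\label{lem:F1}
For $v\in K_i$, the spheres $S^+_v$ and $S^+_{h_i(v)}$ lie on the same leaf of $\F''$. Moreover, $\F''$ satisfies (F1).
\end{lemma}

\begin{proof}
By \eqref{eq:twist} we can pass from $S^+_v$ to $S^-_{\psi(v)}$. The path $\ell_{\psi(v)}$ lies where $\F''=\F'$, and leads from there to $S^-_{\Phi(\psi(v))}$. By \eqref{eq:pair}, this is $S^-_{\psi(h_i(v))}$, and \eqref{eq:twist} takes us on to $S^+_{h_i(v)}$.

Over a ball, the shells in \eqref{eq:twist} form a trivial bundle with connected fibre. Hence, these paths can be chosen smoothly in $v$, with any smoothly prescribed endpoints on the two spheres. Inside $P$, the point $(x_0,y)$ is joined to $S^+_{(x_j,y)}$ by a horizontal path outside $N$ whose $x$-component does not depend on $y$. Concatenating the paths shows that each $g\circ R_g$ is a holonomy map of $T$.
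\end{proof}

We call a point or a sphere \emph{good} if its leaf of $\F''$ meets $B^q_1\subset T$.

\begin{lemma}\label{lem:good}
Every leaf of $\F''$ contains a sphere $S^+_v$. This sphere is good if $v\in U\setminus F$.
\end{lemma}

\begin{proof}
By \eqref{eq:win}, every leaf of $\F'$ meets a window, and so it meets $C$. The two foliations agree outside a compact subset of $\inter C$. Hence, every leaf of $\F''$ also meets $C$, and the first claim follows from \eqref{eq:twist}.

Let $C_0\subset Q$ be the part of $\{3\le r\le4\}$ that lies over $J$. The two foliations agree outside $C_0\cup N$, and the spheres $S^+_v$ miss this set. Detours therefore give the following rule: if a leaf path of $\F'$ avoids $C_0$ and has its endpoints outside $N$, then the endpoints lie on one leaf of $\F''$.

By Lemma~\ref{lem:F1}, the sphere $S^+_v$ is good whenever $v$ is in a window. With \eqref{eq:win}, we conclude:
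\begin{itemize}
\item[$(*)$] a point outside $N$ is good if a leaf path of $\F'$ that avoids $C_0$ joins it to $X$.
\end{itemize}
In particular, $S^-_u$ is good for $u\in J$ with $s\le2$, since we can move from it radially inwards to $|x|=1$.

If $v\in J$, we move from $S^+_v$ radially outwards to $|x|=10$ and apply $(*)$.

Now let $v\in U\setminus(J\cup F)$. Then $D_v$ misses $C_0$, so we can move from $S^+_v$ to the centre $v$. Suppose first that $v\notin\cB^p_5\times J$. Either $v\in X$, or we can move horizontally and radially outwards from $v$ to $X$ without meeting $C_0$. So $(*)$ applies.

Otherwise $v=(x,u)$ with $u\in J$, $|x|<2$ and $s\le3$. If $s\le2$, then $v\in X$ or we reach $X$ by moving radially inwards, and $(*)$ applies again. If $2<s\le3$, then the horizontal disc $B^p_2\times\{u\}$ misses $C_0$ and contains both $v$ and $\hat u$. By the rule above, $S^+_v$ and $S^+_{\hat u}$ lie on one leaf of $\F''$. This leaf contains $S^-_{\psi(\hat u)}$, which is good by \eqref{eq:back}.
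\end{proof}

\begin{lemma}\label{lem:F2}
The foliation $\F''$ satisfies (F2).
\end{lemma}

\begin{proof}
For $u\in J_0$, the horizontal shell $\{5\varepsilon\le|x|\le2\}\times\{u\}$ lies in $Q$ and misses $N$, so it is part of a leaf of $\F''$. It contains the point $(e_1,u)$, and it joins $S^+_{\hat u}$ to $S^-_u$. By \eqref{eq:twist}, the same leaf contains $S^+_{\psi^{-1}(u)}$. Put
\[
\Sigma=\{e_1\}\times[\tfrac72,\tfrac92]\times\cB^{q-1}_{1/2}.
\]
By \eqref{eq:saddle}, these paths realise $H$ as a holonomy map from $\Sigma\cap\{|w|\le\delta/4\}$ to $\inter\Sigma$. In the coordinates $(s-4,w)$ it is linear, with $\lambda=\frac1{10}$ and $\Lambda=\delta^{-1}R$.

Let $L$ be an exceptional leaf. By Lemma~\ref{lem:good} it contains a sphere $S^+_v$, and every such sphere has $v\in F$. If $L$ contains $S^+_{\hat u}$, then it contains $S^+_{\psi^{-1}(u)}$. Hence, $\psi^{-1}(u)\in F$, and $\psi^{-1}(u)=\widehat{H(u)}$ by \eqref{eq:saddle}. By induction, $H^j(u)\in J_0$ and $(e_1,H^j(u))\in L$ for all $j\ge0$. This forces $w=0$ and $H^j(u)\to(4,0)$. Thus, $L$ meets $\inter\Sigma$. The same argument applies to any point $(e_1,u)$ of $L\cap\Sigma$, so $L\cap\Sigma\subset\{w=0\}$.
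\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:deform}]
Concatenate the paths from $\F$ to $\F'$ and from $\F'$ to $\F''$, with a smooth reparametrisation. By Lemmas~\ref{lem:F1} and~\ref{lem:F2}, Theorem~\ref{th:crit} applies to $\F_1=\F''$.
\end{proof}

\section{Foliations of codimension one}\label{sec:one}

A foliation is \emph{minimal} if all its leaves are dense. For $q=1$ we start from the following result.

\begin{theorem}[Meigniez~\cite{Me17}]\label{th:Me}
Every closed connected manifold of dimension at least four with zero Euler characteristic carries a smooth minimal foliation of codimension one.
\end{theorem}

\begin{lemma}\label{lem:plug1}
For $p\ge3$ there is a smooth co-oriented foliation of $\cB^p_1\times S^1$ that is horizontal near the boundary, such that every leaf reaches the boundary and some leaf contains two different boundary spheres.
\end{lemma}

\begin{proof}
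Take a minimal foliation $\mathcal H$ of $S^p\times S^1$. In a connected covering space, every non-empty compact saturated set is the whole space. Indeed, a minimal subset of it projects onto $S^p\times S^1$, so it has interior by Baire's theorem, and is therefore open as well as closed. Consequently, $\mathcal H$ lifts to a minimal foliation of every finite connected cover, and its leaves are unbounded in the infinite cyclic cover. Passing to a double cover if necessary, we assume that $\mathcal H$ is co-oriented.

Call a path \emph{positive} if it is positively transverse to the foliation. A concatenation of positive paths and leaf paths, with at least one positive part, can be deformed into a positive path with the same endpoints. So the points reached by positive paths from a given point form a non-empty open saturated set. By minimality and compactness, any two points are joined by a positive path of uniformly bounded length.

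The classes of positive loops at a base point form a subsemigroup of $\pi_1=\Z$. There are leaf paths with arbitrarily large displacement of either sign in the cyclic cover. Closing them up shows that this semigroup has elements of both signs, so it equals $j\Z$ for some $j\ge1$. In the $j$-fold cover, which is minimal, a positive path joins any two lifts of the base point. Hence, $j=1$.

Thus, some closed transversal is homotopic to a circle $\{y\}\times S^1$. As the dimension is at least four, we may take it to be embedded and isotopic to this circle. By uniqueness of tubular neighbourhoods, an isotopy makes $\mathcal H$ horizontal near $\{y\}\times S^1$. Now remove the product of $S^1$ with a small open ball about $y$. Every leaf of $\mathcal H$ meets $\{y\}\times S^1$ in infinitely many points, so detours give both claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exist}]
Necessity is clear, and for $q\ge2$ sufficiency follows from Theorem~\ref{th:deform}. Let $q=1$, so that $p\ge3$. If $M$ has a foliation of codimension one, then it has a line field and zero Euler characteristic. Let $\F$ be given by Theorem~\ref{th:Me}. It has an embedded closed transversal. Replacing this circle by a perturbation of its double cover if necessary, we obtain a neighbourhood $\R^p\times S^1$ in which $\F$ is horizontal. Let $T\subset\{0\}\times S^1$ be an open arc that is not dense, identified with $(-3,3)$.

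The foliation in Lemma~\ref{lem:plug1} has an increasing holonomy map between two disjoint closed arcs of boundary levels. After conjugation by a diffeomorphism of $S^1$, it realises any prescribed increasing diffeomorphism between two disjoint closed arcs. For $g\in\Gamma$, choose $R_g=\pm1$ so that $g\circ R_g$ is increasing. On $[-2,2]$, this map is a composition of two such diffeomorphisms, through an arc outside $T$.

Insert the resulting $2|\Gamma|$ foliations over disjoint closed balls in $\R^p\setminus\{0\}$. The new foliation satisfies (F1). Each of its leaves contains a point outside the inserted pieces. From that point, a leaf path of $\F$ leads to $(-1,1)\subset T$, and detours turn it into a leaf path of the new foliation. So there are no exceptional leaves, and Theorem~\ref{th:crit} applies.
\end{proof}

\section{Discussion and conclusions}\label{sec:disc}

For $n\ge4$ and $p\ge2$, robust transitivity and stable ergodicity place no restriction on a manifold beyond the existence of a foliation. In codimension at least two, they place none on the path component of the foliation either. Three questions are not settled here.

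\begin{itemize}
\item In codimension one our examples are robustly minimal, but those of Theorem~\ref{th:deform} are not. The two shells associated with the fixed point $(4,0)$ of $H$ close up into a compact leaf. It resembles the leaves produced by vanishing cycles in the work of Novikov~\cite{Novikov} and Sullivan~\cite{Sullivan}. We do not know whether every homotopy class of foliations with $p,q\ge2$ contains a robustly minimal one.
\item For $q=1$ we construct a new foliation, and we do not show that a given one can be deformed into it.
\item Detours require $p\ge2$, and Lemma~\ref{lem:plug1} requires $n\ge4$. Our method says nothing about flows or diffeomorphisms, or about foliations of three-manifolds.
\end{itemize}

\appendix
\section{Establishing ergodicity}

The following argument is the one for quasi-conformal expansion from~\cite{FNR}, specialised to our family. We use the notation of Section~\ref{sec:crit}, and $m$ denotes Lebesgue measure on $T$.

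\begin{lemma}\label{lem:erg}
Let $\G$ be $C^2$, and let $Y$ be a saturated Borel set with $m(B\cap Y)>0$. Then $m(B\setminus Y)=0$.
\end{lemma}

\begin{proof}
Let $y_0\in B$ be a density point of $Y\cap T$, and take $G_k$, $y_k$ and $L_k$ from \eqref{eq:G}. The constants $c_i>0$ below depend only on the finitely many $C^2$ maps $\tilde g$.

Fix $k$ and $z\in B$, and put $z_k=z$ and $z_{j-1}=\tilde g_j(z_j)$. Then $|z_j-y_j|\le2\cdot8^{j-k}$. Since $\log|\det D\tilde g|$ is Lipschitz, we obtain
\begin{equation}\label{eq:det}
|\det DG_k(z)|\ge c_1|\det L_k|\ge c_1\,2^{-q}\|L_k\|^q .
\end{equation}
Next, put $v_j=L_j(z_j-y_j)$. We have $L_j=L_{j-1}D\tilde g_j(y_j)$, so Taylor's formula gives
\[
|v_{j-1}-v_j|\le c_2\|L_{j-1}\|\,|z_j-y_j|^2\le 2c_2\,8^{j-k}\,\|L_{j-1}\|\,\|L_j^{-1}\|\,|v_j| .
\]
Here $\|L_{j-1}\|\,\|L_j^{-1}\|\le23\cond L_j\le46$. It follows that
\[
|G_k(z)-y_0|=|v_0|\le|v_k|\prod_{j=1}^k\bigl(1+92\,c_2\,8^{j-k}\bigr)\le c_3\|L_k\| .
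\]
The embedding $G_k$ moves points within their leaves. Hence, it sends $B\setminus Y$ into the complement of $Y$ in the ball of radius $c_3\|L_k\|$ about $y_0$. Since $\|L_k\|\to0$ and $y_0$ is a density point, \eqref{eq:det} gives
\[
c_1\,2^{-q}\|L_k\|^q\;m(B\setminus Y)\le m\bigl(G_k(B\setminus Y)\bigr)=o\bigl(\|L_k\|^q\bigr).
\]
Thus, $m(B\setminus Y)=0$.
\end{proof}

\end{document}
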